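# The extended weak order of every Coxeter group is a complete lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dyer's two main conjectures on biclosed sets of roots for all Coxeter groups. The biclosed sets form a complete ortholattice, in which the join of a family is the 2-closure of its union. The maximal chains of this lattice are exactly the sets of initial sections of reflection orders. We also prove Barkley's conjecture that the lattice is profinite and semidistributive, and we answer questions of Dyer and of Hohlweg–Labbé on the existence of joins in the weak order. The proof realizes the extended weak order as a quotient of a lattice of torsion pairs.

## 1. Introduction

Let $(W,S)$ be a Coxeter system, possibly of infinite rank, with length function $\ell$ and standard root system $\Phi=\Phi^+\sqcup\Phi^-$. For a root $\gamma$, write $s_\gamma$ for its reflection and put $|\gamma|=\ell(s_\gamma)$.

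A root lies *between* two distinct positive roots $\mu,\nu$ if it belongs to $\mathbb R_{>0}\mu+\mathbb R_{>0}\nu$. A set $A\subseteq\Phi^+$ is *closed* if it contains every root between two of its members. Its *2-closure* $\overline A$ is the smallest closed set containing it. The set $A$ is *biclosed* if both $A$ and $A^c=\Phi^+\setminus A$ are closed.

The *extended weak order* $\mathcal B$ is the set of biclosed sets, ordered by inclusion. Its finite members are the inversion sets $N(w)=\Phi^+\cap w\Phi^-$, and they form a copy of the weak order on $W$ [D19, Lemma 4.1]. A *reflection order* is a total order on $\Phi^+$ all of whose initial sections are biclosed.

The weak order of an infinite Coxeter group is a meet-semilattice [Bj], but never a lattice. Motivated by Kazhdan–Lusztig theory, Dyer proposed that $\mathcal B$ is the right completion.

* **The lattice conjecture** ([D94, Remark 2.14], [D19, §2.5]). The poset $\mathcal B$ is a complete ortholattice, and joins are 2-closures of unions. This is Conjecture 1 of Hohlweg and Labbé [HL], and it motivated their paper.
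* **Conjecture A** ([D93, Remark 2.12], [D19, §2.2]). Every maximal chain of $\mathcal B$ is the set of initial sections of a reflection order.

### Previous results

Both conjectures are known for finite groups [Bj, D19]. Wang [Wa] proved the lattice property for affine groups of rank three. Barkley and Speyer [BS] proved both conjectures for all affine groups, where Conjecture A had also been obtained in unpublished work of Dyer.

Beyond affine type, Barkley, Defant, Hersh, McCammond, McConville and Speyer treated the universal group of rank three [B+1]. They recently proved the lattice property and Conjecture A for all groups of rank three [B+2].

For arbitrary $W$, Dyer proved the join formula for families of inversion sets that have an upper bound in $W$ [D19, Theorem 1.5].

### New results

The following statements hold for every Coxeter system.

**Theorem 1.** *For any family $(A_i)$ of biclosed sets, the set $A=\overline{\bigcup_i A_i}$ is biclosed. Hence $\mathcal B$ is a complete ortholattice, with join $\bigvee_iA_i=A$ and with set complement as orthocomplement. Moreover, every $\gamma\in A\setminus\bigcup_iA_i$ lies between two roots $\mu,\nu\in A$ with $|\mu|,|\nu|<|\gamma|$.*

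**Theorem 2.** *The maximal chains of $\mathcal B$ are exactly the sets of initial sections of reflection orders. In particular, every biclosed set is an initial section of a reflection order, and every cover relation of $\mathcal B$ adds a single root.*

The next theorem was conjectured by Barkley [Ba1, Conjecture 1.2].

**Theorem 3.** *The lattice $\mathcal B$ is an inverse limit of finite lattices, and it is completely semidistributive.*

We also answer Dyer's question in [D19, Remarks 1.5], and both Questions 1 and 2 of [HL].

**Corollary 4.** *Let $X\subseteq W$ and put $N(X)=\bigcup_{w\in X}N(w)$. The following are equivalent:*

1. *$X$ has a join in the weak order;*
2. *the cone spanned by $N(X)$ contains only finitely many roots;*
3. *$\overline{N(X)}$ is finite.*

Dyer also states stronger variants of the lattice conjecture, for closures of arbitrary coclosed or unipodal sets and for quasiparabolic subsets of $\Phi$ [D19, §§2.5–2.6]. We do not address these. His other proposed formula for joins, in terms of Bruhat paths, was disproved by Gao, Peng and Xu [GPX]. Their example does not concern the 2-closure.

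### Method

In §3 we construct a complete lattice $\mathcal L$ of torsion pairs, with an involution for each $s\in S$. Dimension vectors attach roots to certain intervals of $\mathcal L$. These intervals define a map $\pi$ from $\mathcal L$ to sets of positive roots (§4), whose values are biclosed (§5). An induction along reduced words shows that $\pi$ takes joins to 2-closures, and this in turn shows that $\pi$ is onto $\mathcal B$ (§6).

The construction builds on earlier ideas. The relation between weak order and torsion classes of preprojective algebras comes from [BIRS, Mi]. Dana, Speyer and Thomas suggested that it extends to biclosed sets [DST, Remark 6.10], and Barkley confirmed this in type $\widetilde A$ [Ba2]. Our reflection functors adapt those of Baumann and Kamnitzer [BK]. We follow Heng [He] in using fusion categories to handle arbitrary Coxeter matrices. All the properties of reflection functors that we need are proved below.

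## 2. Roots

Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and symmetric form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. Thus $s_\beta(v)=v-(\beta,v)\beta$. Let $V_+$ be the cone spanned by the $\alpha_s$.

We use the following standard facts [BB, Chapter 4]. The reflection $s$ permutes $\Phi^+\setminus\{\alpha_s\}$. For $w\in W$ and $\beta\in\Phi^+$,
$$\ell(ws_\beta)<\ell(w)\iff w\beta\in\Phi^-.\tag{2.1}$$
If $s_1\cdots s_k$ is a reduced word for $w$, then its *inversion sequence* $\beta_j=s_1\cdots s_{j-1}\alpha_{s_j}$, for $1\le j\le k$, lists $N(w)$ without repetition. We call $\beta_k$ the *last root* of the word.

A *line* is the set of positive roots in a two-dimensional subspace spanned by roots. Every line is the positive system of a dihedral reflection subgroup ([D90], [D91, §3]). We call its two simple roots $\mu,\nu$ the *ends* of the line. Put
$$\mu_1=\mu,\quad \mu_2=s_\mu\nu,\quad \mu_3=s_\mu s_\nu\mu,\quad\dots$$
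and define $\nu_1,\nu_2,\dots$ symmetrically. In its *natural* (angular) order, a finite line is $\mu_1,\dots,\mu_m=\nu$, and an infinite line is $\mu_1,\mu_2,\dots,\nu_2,\nu_1$. The definitions give
$$s_{\mu_i}\mu_{i-1}=-\mu_{i+1},\qquad s_{\mu_i}\nu_j=\mu_{2i+j-1}.\tag{2.2}$$
A set is biclosed exactly when it meets every line in an initial or a final segment.

**Lemma 2.1.** *Let $\gamma\in\Phi^+$, with $|\gamma|=2k-1$. There is a reduced word $s_1\cdots s_k$ with last root $\gamma$ whose inversion sequence satisfies the following for every $j<k$.*

*(a) We have $(\beta_j,\gamma)>0$, $\;|\beta_j|<|\gamma|$ and $|s_{\beta_j}\gamma|<|\gamma|$.*

*(b) The root $\gamma$ lies between $\beta_j$ and a positive root $\omega_j$ with $|\omega_j|<|\gamma|$.*

*In particular, if $\gamma$ is not simple, then $|s\gamma|<|\gamma|$ for some $s\in S$.*

*Proof.* Take a reduced word $s_\gamma=s_1\cdots s_{2k-1}$. Since $\gamma\in N(s_\gamma)$, we have $\gamma=\beta_i$ for some $i$. Then
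$$1=s_\gamma s_\gamma=(s_1\cdots s_{i-1})(s_{i+1}\cdots s_{2k-1}).$$
Both factors are reduced, so $i=k$.

Let $j<k$. Then $s_\gamma\beta_j$ is negative, so $(\beta_j,\gamma)>0$. Clearly $|\beta_j|\le 2j-1$. Also $s_{\beta_j}\gamma=s_1\cdots\widehat{s_j}\cdots s_{k-1}\alpha_{s_k}$, so $|s_{\beta_j}\gamma|\le2k-3$. This proves (a).

The reflection in an end of a line permutes the other roots of that line. Hence $\gamma$ is not an end of the line through $\beta_j$ and $\gamma$, and so it lies between $\beta_j$ and an end $\omega_j$. In the dihedral group of this line, $s_\gamma$ has a reduced alternating word of length at least three. We reach $s_{\omega_j}$ by repeatedly deleting a first or last letter. By (2.1), applied in the dihedral group and in $W$, each deletion lowers $\ell$. This proves (b). ∎

For $A\subseteq\Phi^+$, put $\Lambda(A)=A\cup(-A^c)$. Define $s\cdot A\subseteq \Phi^+$ by $\Lambda(s\cdot A)=s\Lambda(A)$. Explicitly,
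$$\alpha_s\in s\cdot A\iff\alpha_s\notin A,\qquad\quad \gamma\in s\cdot A\iff s\gamma\in A\quad(\gamma\ne\alpha_s).$$

**Lemma 2.2.** *If $A$ is biclosed, then so is $s\cdot A$.*

*Proof.* The reflection $s$ permutes the lines that do not contain $\alpha_s$, and it preserves betweenness on them. A line containing $\alpha_s$ has $\alpha_s$ as an end, and $s$ reverses the order of its other roots. In both cases, initial and final segments are carried to initial or final segments. ∎

## 3. A lattice with reflections

In §§3–6 we assume that $S$ is finite. The following proposition is all that later sections use from this one.

**Proposition 3.1.** *There exist a complete lattice $\mathcal L$, an involution $x\mapsto sx$ of the set $\mathcal L$ for each $s\in S$, and a set $D(x,y)\subseteq V_+\setminus\{0\}$ for each pair $x\le y$, with the following properties.*

**(L1)** *If $x<y$, then $D(x,y)\ne\varnothing$. If $x\le x'\le y'\le y$, then $D(x',y')\subseteq D(x,y)$.*

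**(L2)** *For each $s$, the lattice $\mathcal L$ is the disjoint union of two nonempty intervals $\mathcal L_s^-=[\hat0,b_s]$ and $\mathcal L_s^+=[a_s,\hat1]$, called the* sides *of $s$. The involution $s$ maps each side onto the other by an order isomorphism.*

**(L3)** *Let $x\le y$. If $x$ and $y$ are on the same side of $s$, then $D(sx,sy)=sD(x,y)$. Otherwise $\alpha_s\in D(x,y)$.*

**(L4)** *If $x\in\mathcal L_s^-$ and $z=x\vee a_s$, then $x\le sz\le z$ and $D(sz,z)\subseteq\mathbb R_{>0}\alpha_s$.*

We will not need braid relations between these involutions.

### 3.1. Representations

We use the following facts about fusion categories over $\mathbb C$ [EGNO, §3.3, Chapter 4, §8.18].

* A fusion category is a semisimple abelian monoidal category. Its unit $\mathbf 1$ is simple, its tensor product is exact, and every object has finite length and has left and right duals.
* The Frobenius–Perron dimension $d$ is additive, multiplicative, and positive on nonzero objects.
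* For each integer $m\ge3$, the Verlinde category of $\mathfrak{sl}_2$ at level $m-2$ is a fusion category with a self-dual object of dimension $2\cos(\pi/m)$.

Taking a Deligne product of finitely many Verlinde categories, we obtain a fusion category $\mathcal C$ with self-dual objects $X_{st}=X_{ts}$, for $s\neq t$, such that
$$d(X_{st})=2\cos(\pi/m_{st}).$$
Here $X_{st}=0$ if $m_{st}=2$, and $X_{st}=\mathbf1\oplus\mathbf1$ if $m_{st}=\infty$. We suppress associativity isomorphisms. For each ordered pair $s\ne t$, fix duality morphisms
$$\eta_{st}:\mathbf1\to X_{st}\otimes X_{ts},\qquad\varepsilon_{st}:X_{ts}\otimes X_{st}\to\mathbf1$$
satisfying the triangle identities.

Consider objects $M_s\in\mathcal C$ for $s\in S$, and morphisms $f_{st}:X_{st}\otimes M_t\to M_s$ for $s\ne t$. Giving $f_{ts}$ is equivalent to giving a morphism $g_{st}:M_s\to X_{st}\otimes M_t$, through the natural bijection
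$$g_{st}=(1\otimes f_{ts})(\eta_{st}\otimes1),\qquad f_{ts}=(\varepsilon_{st}\otimes1)(1\otimes g_{st}).$$
Call these data a *representation* $M$ if
$$\sum_{t\ne s}f_{st}g_{st}=0\qquad\text{for every }s\in S.\tag{3.1}$$
A morphism of representations is a family $h_s:M_s\to N_s$ commuting with all the $f_{st}$.

Representations form an abelian category $\mathcal A$. Kernels and cokernels are computed at each vertex, and all objects have finite length. Put
$$\underline{\dim}\,M=\sum_sd(M_s)\alpha_s\in V_+.$$
This vector is nonzero if $M\neq0$.

If all $m_{st}\le3$, one can instead take $\mathcal C$ to be the category of finite-dimensional vector spaces. With suitable signs in the $\eta_{st}$, the category $\mathcal A$ then consists of the finite-dimensional modules over the usual preprojective algebra.

For $Y\in\mathcal C$, tensoring all the data on the right by $Y$ defines an exact functor $M\mapsto M\otimes Y$ on $\mathcal A$. Tensoring with the duals of $Y$ gives its left and right adjoints.

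### 3.2. Reflection functors

Fix $s\in S$ for the rest of this section. For $M\in\mathcal A$, put $\widetilde M=\bigoplus_{t\ne s}X_{st}\otimes M_t$. The morphisms involving the vertex $s$ assemble into
$$\widetilde M\xrightarrow{\ f\ }M_s\xrightarrow{\ g\ }\widetilde M,$$
and relation (3.1) at $s$ says that $fg=0$. In the relation at $t\neq s$, the only term involving $s$ is
$$f_{ts}g_{ts}=(\varepsilon_{st}\otimes1)(1\otimes g_{st}f_{st})(\eta_{ts}\otimes1).$$
This term depends only on the composite $gf$. We therefore obtain another representation if we replace $(M_s,f,g)$ by any $(M'_s,f',g')$ with $f'g'=0$ and $g'f'=gf$, leaving the other data unchanged.

Define functors $\Sigma^+$ and $\Sigma^-$ by the replacements
$$\Sigma^+M:\ \ \widetilde M\xrightarrow{\,gf\,}\ker f\hookrightarrow\widetilde M,\qquad\qquad
\Sigma^-M:\ \ \widetilde M\twoheadrightarrow\operatorname{coker}g\xrightarrow{\,gf\,}\widetilde M.$$
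They commute with $-\otimes Y$.

Let $E_s$ be the simple representation with $\mathbf1$ at $s$ and $0$ elsewhere. Let $\mathcal E_s=\{E_s\otimes Y:Y\in\mathcal C\}$ be the class of representations supported at $s$. Both functors vanish on $\mathcal E_s$.

For a class $\mathcal X$ of objects, write $\mathcal X^\perp=\{N:\operatorname{Hom}(\mathcal X,N)=0\}$ and ${}^\perp\mathcal X=\{M:\operatorname{Hom}(M,\mathcal X)=0\}$. Then $M\in{}^\perp\mathcal E_s$ exactly when $f$ is an epimorphism, and $M\in\mathcal E_s^\perp$ exactly when $g$ is a monomorphism. In particular, $\Sigma^+M\in\mathcal E_s^\perp$ for every $M$.

**Lemma 3.2.**

*(a) $\operatorname{Hom}(\Sigma^-M,N)\cong\operatorname{Hom}(M,\Sigma^+N)$.*

*(b) If $M\in{}^\perp\mathcal E_s$, then $\Sigma^-\Sigma^+M\cong M$ and $\underline{\dim}\,\Sigma^+M=s(\underline{\dim}\,M)$. If $M\in\mathcal E_s^\perp$, then $\Sigma^+\Sigma^-M\cong M$ and $\underline{\dim}\,\Sigma^-M=s(\underline{\dim}\,M)$.*

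*(c) There is a morphism $M\to\Sigma^+M$ whose kernel and cokernel lie in $\mathcal E_s$.*

*Proof.* (a) Let $(h_t:M_t\to N_t)_{t\ne s}$ commute with the structure maps not involving $s$, and let $\tilde h:\widetilde M\to\widetilde N$ be the induced morphism. This family extends to a morphism $\Sigma^-M\to N$ exactly when
$$f^N\tilde h\,g^M=0\qquad\text{and}\qquad g^Nf^N\tilde h=\tilde h\,g^Mf^M.$$
The extension is unique, since its component at $s$ must be induced by $f^N\tilde h$. The same two equations say that the family extends uniquely to a morphism $M\to\Sigma^+N$, with component $\tilde hg^M$ at $s$.

(b) If $f$ is an epimorphism, then $\widetilde M/\ker f\cong M_s$, which gives the first isomorphism. Moreover,
$$d(\ker f)=\sum_{t\ne s}2\cos(\pi/m_{st})\,d(M_t)-d(M_s),$$
and this is the coefficient of $\alpha_s$ in $s(\underline{\dim}\,M)$. The second statement is dual.

(c) Take $g:M_s\to\ker f$ at $s$, and the identity elsewhere. ∎

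### 3.3. Proof of Proposition 3.1

A *torsion pair* is a pair $(\mathcal T,\mathcal F)$ of classes in $\mathcal A$ with $\mathcal T={}^\perp\mathcal F$ and $\mathcal F=\mathcal T^\perp$. Any class ${}^\perp\mathcal X$ occurs as a $\mathcal T$, and any class $\mathcal X^\perp$ occurs as an $\mathcal F$. The class $\mathcal T$ is closed under quotients and extensions, and $\mathcal F$ is closed under subobjects and extensions. By finite length, every object has a subobject in $\mathcal T$ with quotient in $\mathcal F$.

Call a class *stable* if it is closed under all the functors $-\otimes Y$. By adjunction, if $\mathcal X$ is stable, then so are $\mathcal X^\perp$ and ${}^\perp\mathcal X$.

Let $\mathcal L$ be the set of torsion pairs $x=(\mathcal T_x,\mathcal F_x)$ whose classes are stable, ordered by inclusion of the classes $\mathcal T_x$. It is a complete lattice: meets are given by intersecting the classes $\mathcal T$, and joins by intersecting the classes $\mathcal F$. For $x\le y$, put
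$$D(x,y)=\{\underline{\dim}\,M:\ 0\ne M\in\mathcal T_y\cap\mathcal F_x\}.$$

**(L1).** If $M\in\mathcal T_y\setminus\mathcal T_x$, then $M$ has a nonzero quotient in $\mathcal F_x$, and this quotient lies in $\mathcal T_y$. The second statement is clear.

**(L2).** The simple object $E_s$ lies in exactly one of $\mathcal T_x$ and $\mathcal F_x$. By stability, all of $\mathcal E_s$ lies in the same class. Put
$$\mathcal L_s^+=\{x:\mathcal E_s\subseteq\mathcal T_x\},\qquad \mathcal L_s^-=\{x:\mathcal E_s\subseteq\mathcal F_x\}.$$
These are the intervals $[a_s,\hat1]$ and $[\hat0,b_s]$, where $\mathcal F_{a_s}=\mathcal E_s^\perp$ and $\mathcal T_{b_s}={}^\perp\mathcal E_s$.

For $x\in\mathcal L_s^-$ and $y\in\mathcal L_s^+$, define $sx$ and $sy$ by
$$\mathcal T_{sx}={}^\perp(\Sigma^+\mathcal F_x)=\{M:\Sigma^-M\in\mathcal T_x\},$$
$$\mathcal F_{sy}=(\Sigma^-\mathcal T_y)^\perp=\{N:\Sigma^+N\in\mathcal F_y\}.$$
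In each line, the second equality is Lemma 3.2(a). Both maps preserve order. Since $\Sigma^\pm$ vanish on $\mathcal E_s$, we have $sx\in\mathcal L_s^+$ and $sy\in\mathcal L_s^-$.

Every $M\in\mathcal T_x$ lies in ${}^\perp\mathcal E_s$. Hence $M\cong\Sigma^-\Sigma^+M$, and so $\Sigma^+M\in\mathcal T_{sx}$. Thus $\Sigma^-\mathcal T_{sx}=\mathcal T_x$ up to isomorphism, which gives $s(sx)=x$. Dually, $\Sigma^+\mathcal F_{sy}=\mathcal F_y$ and $s(sy)=y$.

**(L3).** If $x\le y$ are on different sides, then $E_s\in\mathcal T_y\cap\mathcal F_x$, so $\alpha_s\in D(x,y)$.

Suppose that $x\le y$ both lie in $\mathcal L_s^-$, and let $M\in\mathcal T_y\cap\mathcal F_x$. We have just seen that $\Sigma^+M\in\mathcal T_{sy}$. Also $\Sigma^+M\in\Sigma^+\mathcal F_x\subseteq\mathcal F_{sx}$. By Lemma 3.2(b), $sD(x,y)\subseteq D(sx,sy)$. If $x\le y$ both lie in $\mathcal L_s^+$, the dual argument with $\Sigma^-$ gives the same inclusion. Applying the inclusion to the pair $sx\le sy$ gives equality.

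**(L4).** We have $\mathcal F_z=\mathcal F_x\cap\mathcal E_s^\perp$. Since $\Sigma^+N$ always lies in $\mathcal E_s^\perp$,
$$\mathcal F_{sz}=\{N:\Sigma^+N\in\mathcal F_x\}.$$
Let $\theta:N\to\Sigma^+N$ be the morphism of Lemma 3.2(c). Its kernel and cokernel lie in $\mathcal E_s\subseteq\mathcal F_x$.

If $N\in\mathcal F_{sz}$, then both the kernel and the image of $\theta$ lie in $\mathcal F_x$. So $N\in\mathcal F_x$, which proves $x\le sz$.

If $N\in\mathcal F_z$, then $\theta$ is a monomorphism, because $N\in\mathcal E_s^\perp$. So $\Sigma^+N$ is an extension of two objects of $\mathcal F_x$, and $N\in\mathcal F_{sz}$. This proves $sz\le z$.

Finally, if $N\in\mathcal T_z\cap\mathcal F_{sz}$, then $\Sigma^+N\in\mathcal F_z$. Hence $\theta=0$ and $N\in\mathcal E_s$. This proves $D(sz,z)\subseteq\mathbb R_{>0}\alpha_s$. ∎

## 4. From the lattice to roots

For $\gamma\in\Phi^+$, a *$\gamma$-step* is a pair $(u,v)$ in $\mathcal L$ with $u<v$ and $D(u,v)\subseteq\mathbb R_{>0}\gamma$. For example, the pair $(sz,z)$ in (L4) is an $\alpha_s$-step.

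**Lemma 4.1.** *Let $(u,v)$ be a $\gamma$-step, and let $s\in S$.*

*(a) If $\gamma\neq\alpha_s$, then $u$ and $v$ are on the same side of $s$, and $(su,sv)$ is an $s\gamma$-step.*

*(b) If $\gamma=\alpha_s$, then $u\in\mathcal L_s^-$ and $v=su$.*

*Proof.* Part (a) follows from (L3), since distinct positive roots are not proportional.

An $\alpha_s$-step $(u',v')$ cannot lie on one side of $s$. Otherwise $D(su',sv')$ would contain a negative multiple of $\alpha_s$, by (L1) and (L3). So in (b) we have $u\in\mathcal L_s^-$ and $v\in\mathcal L_s^+$.

Put $z=u\vee a_s$. Then $u\le sz\le z\le v$ by (L4). If $u<sz$ or $z<v$, that pair would be an $\alpha_s$-step on one side of $s$. Hence $u=sz$ and $v=z$. ∎

For a nonempty reduced word $\mathbf w=s_1\cdots s_k$, put
$$U(\mathbf w)=\{x\in\mathcal L:\ s_{k-1}(\cdots(s_1x)\cdots)\in\mathcal L^+_{s_k}\}.$$

**Lemma 4.2.** *Let $\gamma$ be the last root of $\mathbf w$, and write $U=U(\mathbf w)$.*

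*(a) Let $(u,v)$ be a $\beta$-step. If $\beta=\gamma$, then $u\notin U$ and $v\in U$. If $\beta\ne\gamma$, then $u\in U\iff v\in U$.*

*(b) The set $U$ is an upper set. If $x\le y$, with $x\notin U$ and $y\in U$, then the interval $[x,y]$ contains a $\gamma$-step.*

*Proof.* We use induction on $k$. For $k=1$, part (a) is Lemma 4.1, and part (b) follows from (L2) and (L4).

Let $k>1$. Put $s=s_1$ and $U'=U(s_2\cdots s_k)$, so that $x\in U\iff sx\in U'$. The last root of $s_2\cdots s_k$ is $s\gamma$. Both $\gamma$ and $s\gamma$ are positive, so neither equals $\alpha_s$.

(a) If $\beta\neq\alpha_s$, apply the induction hypothesis to the $s\beta$-step $(su,sv)$. If $\beta=\alpha_s$, then $s$ interchanges $u$ and $v$. Since $\alpha_s\ne s\gamma$, induction gives $u\in U'\iff v\in U'$. This says that $v\in U\iff u\in U$.

(b) Let $x\le y$. First suppose that they are on the same side of $s$. Then $s$ is an order isomorphism from $[x,y]$ to $[sx,sy]$. By induction, $x\in U$ implies $y\in U$. If $x\notin U$ and $y\in U$, then $[sx,sy]$ contains an $s\gamma$-step, whose image under $s$ is a $\gamma$-step in $[x,y]$.

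Now suppose that $x\in\mathcal L_s^-$ and $y\in\mathcal L_s^+$. Put $z=x\vee a_s$, so that
$$x\le sz\le z\le y.$$
The middle pair is an $\alpha_s$-step, so $sz\in U\iff z\in U$ by (a). Each of the two outer pairs lies on one side of $s$. Both assertions now follow from the previous case. ∎

Define
$$\pi(x)=\{\gamma\in\Phi^+:\text{ there is a $\gamma$-step $(u,v)$ with }v\le x\},$$
and abbreviate $\Lambda(\pi(x))$ to $\Lambda(x)$.

The set $U(\mathbf w)$ is the preimage of $\mathcal L_{s_k}^+$ under a bijection, so it is neither empty nor all of $\mathcal L$. Being an upper set, it contains $\hat1$ and does not contain $\hat0$. Lemma 4.2 therefore gives
$$\gamma\in\pi(x)\iff x\in U(\mathbf w)\qquad\text{for every reduced word $\mathbf w$ with last root }\gamma.\tag{4.1}$$

**Proposition 4.3.**

*(a) The map $\pi$ preserves order, $\pi(\hat0)=\varnothing$ and $\pi(\hat1)=\Phi^+$. Also, $\alpha_s\in\pi(x)$ exactly when $x\in\mathcal L_s^+$.*

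*(b) If $x\le y$ and $\gamma\in\pi(y)\setminus\pi(x)$, then $[x,y]$ contains a $\gamma$-step.*

*(c) We have $\pi(sx)=s\cdot\pi(x)$. Equivalently, $\Lambda(sx)=s\Lambda(x)$.*

*(d) If $(u,v)$ is a $\gamma$-step, then $\pi(v)=\pi(u)\sqcup\{\gamma\}$, and the set $\Lambda(v)\setminus\{\gamma\}$ is invariant under $s_\gamma$.*

*Proof.* Parts (a) and (b), and the first assertion of (d), follow from (4.1) and Lemma 4.2.

(c) The two sets agree at $\alpha_s$ by (L2). For a positive root $\gamma\ne\alpha_s$, we must show that $\gamma\in\pi(x)\iff s\gamma\in\pi(sx)$. Write $\gamma=w\alpha_t$. Replacing $(\gamma,w,x)$ by $(s\gamma,sw,sx)$ if necessary, we may assume that $\ell(sw)>\ell(w)$.

Let $\mathbf w$ be a reduced word for $w$, followed by $t$. By (2.1), both $\mathbf w$ and $s\mathbf w$ are reduced. Their last roots are $\gamma$ and $s\gamma$. By definition, $x\in U(\mathbf w)\iff sx\in U(s\mathbf w)$, so (4.1) gives the claim.

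(d) We show that $\Lambda(v)=s_\gamma\Lambda(u)$ by induction on $|\gamma|$. If $\gamma$ is simple, use Lemma 4.1(b) and part (c). Otherwise choose $s$ with $|s\gamma|<|\gamma|$, apply the induction hypothesis to the $s\gamma$-step $(su,sv)$, and use (c).

The invariance follows, because $\Lambda(v)\setminus\{\gamma\}=\Lambda(u)\setminus\{-\gamma\}$. ∎

## 5. The sets $\pi(x)$ are biclosed

**Proposition 5.1.** *For every $x\in\mathcal L$, the set $\pi(x)$ is biclosed.*

*Proof.* Enumerate the countable set $\Phi^+$, and start with the finite chain $\hat0\le x\le\hat1$. For each root $\gamma$ in turn, the current chain has consecutive elements $y<y'$ with $\gamma\in\pi(y')\setminus\pi(y)$. Use Proposition 4.3(b) to insert a $\gamma$-step $(u_\gamma,v_\gamma)$ in $[y,y']$.

The union of these finite chains is a chain, so its images under $\pi$ are nested. Since $\pi(v_\gamma)=\pi(u_\gamma)\sqcup\{\gamma\}$, the rule
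$$\beta\prec\gamma\iff\beta\in\pi(u_\gamma)$$
defines a total order on $\Phi^+$, of which $\pi(x)$ is an initial section. It suffices to show that $\prec$ restricts on each line to the natural order or its reverse.

For distinct positive roots $\beta$ and $\gamma$, Proposition 4.3(d) gives the following.

(i) If $s_\gamma\beta$ is negative, then exactly one of $\beta$ and $-s_\gamma\beta$ precedes $\gamma$.

(ii) If $s_\gamma\beta$ is positive, then $\beta\prec\gamma\iff s_\gamma\beta\prec\gamma$.

Consider a line, in the notation of §2. By (i) and (2.2), whenever $\mu_i$ is not an end, exactly one of $\mu_{i-1}$ and $\mu_{i+1}$ precedes it. So the sequence $\mu_1,\mu_2,\dots$ is monotone for $\prec$. This settles the case of a finite line.

On an infinite line, the sequence $\nu_1,\nu_2,\dots$ is also monotone. By (ii) and (2.2),
$$\nu_j\prec\mu_i\iff\mu_{2i+j-1}\prec\mu_i.$$
Hence all the $\mu_i$ precede all the $\nu_j$ if $(\mu_i)$ is increasing, and they all follow the $\nu_j$ if $(\mu_i)$ is decreasing. The same statement holds with $\mu$ and $\nu$ interchanged. So one sequence is increasing and comes first, while the other is decreasing. This is the natural order or its reverse. ∎

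## 6. Joins

**Lemma 6.1.** *Let $z=\bigvee_ix_i$ in $\mathcal L$, and let $\gamma\in\pi(z)\setminus\bigcup_i\pi(x_i)$. Let $s_1\cdots s_k$ be a reduced word with inversion sequence $\beta_1,\dots,\beta_k=\gamma$. Then for some $j<k$, both $\beta_j$ and $s_{\beta_j}\gamma$ lie in $\Lambda(z)$.*

*Proof.* The family is nonempty, since $\pi(\hat0)=\varnothing$. We use induction on $k$, and put $s=s_1$.

The case $k=1$ cannot occur. In that case all the $x_i$ would lie in the interval $\mathcal L_s^-$, while their join would not.

Let $k>1$. If $z\in\mathcal L_s^-$, put $y_i=x_i$. If $z\in\mathcal L_s^+$, put $y_i=x_i\vee a_s$. In both cases $z=\bigvee_iy_i$, and all the $y_i$ are on the same side of $s$ as $z$. By (L2),
$$sz=\bigvee_i sy_i.$$

Suppose first that $\gamma\notin\pi(y_i)$ for all $i$. By Proposition 4.3(c), we have $s\gamma\in\pi(sz)\setminus\bigcup_i\pi(sy_i)$. Apply the induction hypothesis to the word $s_2\cdots s_k$. It gives an index $2\le j<k$ such that $s\beta_j$ and $s(s_{\beta_j}\gamma)$ lie in $\Lambda(sz)=s\Lambda(z)$, as required.

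Suppose instead that $\gamma\in\pi(y_i)$ for some $i$. Then $y_i\ne x_i$, so $x_i\in\mathcal L_s^-$ and $y_i=x_i\vee a_s$. By (L4), the pair $(sy_i,y_i)$ is an $\alpha_s$-step. Proposition 4.3(d) shows that $\alpha_s$ and $s\gamma$ both lie in $\pi(y_i)\subseteq\pi(z)$. So $j=1$ works. ∎

**Proposition 6.2.** *Let $z=\bigvee_ix_i$. Every $\gamma\in\pi(z)\setminus\bigcup_i\pi(x_i)$ lies between two roots $\mu,\nu\in\pi(z)$ with $|\mu|,|\nu|<|\gamma|$. Consequently,*
$$\pi\Big(\bigvee_ix_i\Big)=\overline{\bigcup_i\pi(x_i)}.\tag{6.1}$$

*Proof.* Apply Lemma 6.1 to the word given by Lemma 2.1. We obtain $j<k$ such that $\beta_j\in\pi(z)$ and $\delta=s_{\beta_j}\gamma\in\Lambda(z)$. Here
$$\gamma=\delta+c\beta_j,\qquad c=(\beta_j,\gamma)>0,\qquad |\beta_j|,|\delta|<|\gamma|.$$

If $\delta$ is positive, then $\delta\in\pi(z)$, and we take $\mu=\beta_j$ and $\nu=\delta$.

If $\delta$ is negative, then $-\delta\notin\pi(z)$, and $\beta_j$ lies between $-\delta$ and $\gamma$. With $\omega_j$ as in Lemma 2.1(b), the four roots
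$$-\delta,\quad\beta_j,\quad\gamma,\quad\omega_j$$
occur in this order on a line. The complement of $\pi(z)$ is closed by Proposition 5.1. It contains $-\delta$ and does not contain $\gamma$, so it does not contain $\omega_j$. We take $\mu=\beta_j$ and $\nu=\omega_j$.

Induction on $|\gamma|$ now gives the inclusion $\subseteq$ in (6.1). The reverse inclusion holds because $\pi(z)$ is closed and contains each $\pi(x_i)$. ∎

**Theorem 6.3.** *The map $\pi:\mathcal L\to\mathcal B$ is surjective, and it preserves arbitrary joins and meets.*

*Proof.* We first prove the following claim by induction on $|\gamma|$:

*For every biclosed set $A$ and every $\gamma\in A$, there is $x\in\mathcal L$ with $\gamma\in\pi(x)\subseteq A$.*

If $\gamma=\alpha_s$, take $x=a_s$. Indeed $a_s=s\hat0$ by (L2), so $\pi(a_s)=\{\alpha_s\}$.

Otherwise choose $s$ with $|s\gamma|<|\gamma|$. The set $s\cdot A$ is biclosed by Lemma 2.2. By induction, there is $y$ with $s\gamma\in\pi(y)\subseteq s\cdot A$. If $\alpha_s\in s\cdot A$, replace $y$ by $y\vee a_s$. By (6.1), we still have $\pi(y)\subseteq s\cdot A$.

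Now $\alpha_s$ lies in both or in neither of $\pi(y)$ and $s\cdot A$, so acting by $s$ preserves the inclusion between them. Hence $\gamma\in\pi(sy)\subseteq A$, which proves the claim.

Given a biclosed set $A$, choose such an element $x_\gamma$ for each $\gamma\in A$. Then (6.1) gives $\pi(\bigvee_\gamma x_\gamma)=A$. So $\pi$ is surjective. It preserves joins by (6.1).

For meets, we check that the opposite lattice, with the same sets $D$ and the same involutions, also satisfies (L1)–(L4). Only (L4) needs an argument. Let $y\in\mathcal L_s^+$, and put $u=y\wedge b_s$ and $z=u\vee a_s$. Then $u\le sz\le z\le y$. Since also $sz\le b_s$, we get $sz=u$. So $u\le su\le y$ and $D(u,su)\subseteq\mathbb R_{>0}\alpha_s$, as required.

By (4.1), the map attached to the opposite lattice is $x\mapsto\pi(x)^c$. Formula (6.1) for the opposite lattice therefore says that $\pi$ preserves meets. ∎

## 7. Proofs of the main results

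Now let $S$ be arbitrary. For a finite set $J\subseteq S$, let $\Phi_J^+$ be the set of positive roots in the span of $\{\alpha_s:s\in J\}$. It is the positive system of the parabolic subgroup $W_J$, whose length function is the restriction of $\ell$.

If a root of $\Phi_J^+$ lies between two positive roots, then both belong to $\Phi_J^+$. Hence biclosed subsets of $\Phi_J^+$ are biclosed in $\Phi^+$, and
$$\overline X\cap\Phi_J^+=\overline{X\cap\Phi_J^+}\qquad\text{for all }X\subseteq\Phi^+.\tag{7.1}$$

### Proof of Theorem 1

If $S$ is finite, use Theorem 6.3 to write $A_i=\pi(x_i)$. By Proposition 6.2, $\overline{\bigcup_iA_i}=\pi(\bigvee_ix_i)$. This set is biclosed by Proposition 5.1, and Proposition 6.2 also gives the last assertion of the theorem.

Both conclusions extend to arbitrary $S$ by (7.1), since every line lies in some $\Phi_J^+$.

The set $\overline{\bigcup_iA_i}$ is then the least biclosed set containing all the $A_i$. So $\mathcal B$ is a complete lattice. Complementation is an order-reversing involution with $A\vee A^c=\Phi^+$ and $A\wedge A^c=\varnothing$. ∎

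### Proof of Theorem 2

Let $A\subseteq B$ be biclosed, and suppose that $B\setminus A$ contains two distinct roots $\beta,\gamma$. We show that some biclosed set lies strictly between $A$ and $B$.

Choose a finite set $J$ with $\beta,\gamma\in\Phi_J^+$, and apply Theorem 6.3 to $W_J$. It gives $x,y$ with $\pi(x)=A\cap\Phi_J^+$ and $\pi(y)=B\cap\Phi_J^+$. Replacing $y$ by $x\vee y$, we may assume that $x\le y$.

Take a $\gamma$-step $(u,v)$ in $[x,y]$. Since $\pi(v)=\pi(u)\sqcup\{\gamma\}$, one of the sets $\pi(u),\pi(v)$ contains exactly one of $\beta,\gamma$. Call that set $C$. By Theorem 1, the set $\overline{A\cup C}$ is biclosed. It lies between $A$ and $B$, and it meets $\Phi_J^+$ in $C$ by (7.1). So it differs from both $A$ and $B$.

Now let $\mathcal M$ be a maximal chain of $\mathcal B$. Unions and intersections of chains of biclosed sets are biclosed, so $\mathcal M$ is closed under unions and intersections. For $\gamma\in\Phi^+$, let $A_\gamma$ be the largest member of $\mathcal M$ not containing $\gamma$, and let $B_\gamma$ be the smallest member containing it. By maximality, no biclosed set lies strictly between them. Hence $B_\gamma=A_\gamma\sqcup\{\gamma\}$.

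The rule $\beta\prec\gamma\iff\beta\in A_\gamma$ therefore defines a total order on $\Phi^+$. Every member of $\mathcal M$ is an initial section. Every initial section $I$ equals $\bigcup_{\gamma\in I}B_\gamma$, so it belongs to $\mathcal M$. Thus $\prec$ is a reflection order whose set of initial sections is $\mathcal M$.

Conversely, the initial sections of a total order form a maximal chain even among all subsets of $\Phi^+$. The remaining assertions follow because every chain extends to a maximal one. ∎

### Proof of Theorem 3

*Inverse limit.* For a finite set $J\subseteq S$ and an integer $n$, the set $F=\{\gamma\in\Phi_J^+:|\gamma|\le n\}$ is finite. By the last assertion of Theorem 1, the set $(\bigvee_iA_i)\cap F$ is obtained from $\bigcup_i(A_i\cap F)$ by repeatedly adding roots of $F$ that lie between roots already present. So it depends only on the sets $A_i\cap F$. By complementation, the same is true for meets.

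Hence $\mathcal B_F=\{A\cap F:A\in\mathcal B\}$ is a finite quotient lattice of $\mathcal B$. The sets $F$ form a directed family with union $\Phi^+$, and biclosedness is a condition on three roots at a time. Therefore $\mathcal B=\varprojlim_F\mathcal B_F$.

*Semidistributivity.* We first record an observation.

$(*)$ If a nonempty family of biclosed sets $B_i$ agree on the inversion sequence $\beta_1,\dots,\beta_k$ of a reduced word, then $B=\bigvee_iB_i$ agrees with them there.

To see this, let $s$ be the first letter of the word. The map $A\mapsto s\cdot A$ interchanges the intervals $[\varnothing,\Phi^+\setminus\{\alpha_s\}]$ and $[\{\alpha_s\},\Phi^+]$ of $\mathcal B$ by order isomorphisms. All the $B_i$ lie in one of these intervals. So $B$ lies in it too, and $s\cdot B=\bigvee_is\cdot B_i$. Now $(*)$ follows by induction on $k$.

By complementation, it suffices to prove complete meet-semidistributivity. Suppose that $A\wedge B_i=C$ for all members of a nonempty family $(B_i)$. Put $B=\bigvee_iB_i$ and $E=A\wedge B\supseteq C$. We must show that $E=C$. If not, choose $\gamma\in E\setminus C$ with $|\gamma|$ minimal. Then $E$ and $C$ agree on all positive roots $\beta$ with $|\beta|<|\gamma|$.

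No $B_i$ contains $\gamma$. Otherwise $\gamma$ would lie in $C^c=A^c\vee B_i^c$ but not in $A^c\cup B_i^c$. By Theorem 1, it would lie between two roots $\mu,\nu\in C^c$ with $|\mu|,|\nu|<|\gamma|$. These roots belong to the closed set $E^c$, which contradicts $\gamma\in E$.

Take the word for $\gamma$ given by Lemma 2.1, and let $j<k$. If $\beta_j\in C$, then $\beta_j$ lies in every $B_i$. If $\beta_j\notin C$, then $\beta_j\notin E$. Since $E^c$ is closed, this forces $\omega_j\in E$, and hence $\omega_j\in C\subseteq B_i$ for every $i$. Each $B_i$ is closed and omits $\gamma$, so no $B_i$ contains $\beta_j$.

Thus the $B_i$ agree on $\beta_1,\dots,\beta_k=\gamma$. By $(*)$ we get $\gamma\notin B$, which contradicts $\gamma\in E$. ∎

### Proof of Corollary 4

If $X$ has a join $w$, then every root in the cone spanned by $N(X)$ is positive and is made negative by $w^{-1}$. So it lies in the finite set $N(w)$, and (1) implies (2).

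The roots in this cone form a closed set containing $N(X)$, so (2) implies (3).

If (3) holds, then $\overline{N(X)}$ is a finite biclosed set by Theorem 1. It therefore equals $N(w)$ for some $w\in W$, and this $w$ is the join of $X$. ∎
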